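\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{The Keller-Segel system after blow-up: the limit of vanishing logistic damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Logistic damping, however weak, suppresses blow-up in the planar Keller-Segel system
\begin{equation}\tag{$\ast$}
u_t=\Delta u-\nabla\cdot(u\nabla v)+\kappa u-\e u^2,\qquad v=(-\Delta_{\R^2})^{-1}u .
\end{equation}
We determine the limit $\e\to0$ for arbitrary data and for all time. The whole family converges to a measure of the form
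$$\rho(x,t)\,dx+8\pi\sum_{j=1}^{N(t)}\delta_{x_j(t)} .$$
The points are created by blow-up, move with the chemical gradient, destroy all the mass that falls on them, and disappear only by merging. The limit problem has a unique global solution, which depends continuously on the data and is classical outside a locally finite set of times. The same limit is obtained for every damping $\e u^2\log^p(e+u)$ with $p\ge-1$. This gives a well-posed continuation of all blow-up solutions of the undamped system.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns what happens after blow-up in the Keller-Segel model
\begin{equation}\label{ks}
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \nabla v=K*u,\qquad K(x)=-\frac{x}{2\pi|x|^2},\quad x\in\R^2,
\end{equation}
where $u\ge0$ is a density of cells and $v$ is the chemical that they emit and follow. The mass $M=\int u$ is conserved, and
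$$\frac{d}{dt}\int_{\R^2}|x|^2u\,dx=4M-\frac{M^2}{2\pi},$$
so solutions with $M>8\pi$ and finite second moment blow up in finite time \cite{JL,BDP}.

Much is known up to the blow-up time $T$. Solutions concentrating the steady state $8(1+|y|^2)^{-2}$ at the scale
$$\lambda(t)\approx 2e^{-\frac{\gamma+2}{2}}\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}},$$
with $\gamma$ Euler's constant, were found in \cite{HV,RS,CGMN}. Mizoguchi \cite{Mi} showed that there is no other radial blow-up; see \cite{BC} for the full radial classification. Buseghin, D\'avila, del Pino and Musso \cite{BDdPM} produced this behaviour simultaneously at any $k$ given points, with total mass $km$ for any $m$ slightly above $8\pi$. Two bubbles can also collide at one point \cite{CGMN2}. In general each blow-up point carries a mass in $8\pi\mathbb N$ \cite{Su,CLW}.

To go past $T$ one regularizes \eqref{ks} and removes the regularization. For regularizations that conserve mass, Vel\'azquez \cite{Ve} formally derived a law for growing point masses. Dolbeault and Schmeiser \cite{DS} and Luckhaus, Sugiyama and Vel\'azquez \cite{LSV} obtained weak measure solutions along subsequences. These works indicate that the limit depends on the regularization.

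The most common way to prevent blow-up in the biological literature does not conserve mass. It consists in adding a logistic term:
\begin{equation}\label{kse}
u_t=\Delta u-\nabla\cdot(u\nabla v)+\kappa u-\e f(u),\qquad \nabla v=K*u,
\end{equation}
with $\kappa\ge0$ and $f(u)=u^2$. After a normalization of $u$, $\e$ is the ratio of the death rate to the chemotactic sensitivity, so small $\e$ also means strong chemotaxis. In two dimensions such models have global solutions for every $\e>0$ \cite{OTYM,TW}, and so do some with weaker damping \cite{Xi}. For small $\e$ the density can become very large \cite{Wi}, and steady states made of several spikes exist \cite{KWX}. Simulations of related models show aggregates that repeatedly emerge and merge \cite{PH}. With $\kappa=0$, \eqref{kse} is the fertilization model of Kiselev and Ryzhik \cite{KR} without ambient flow. They proved that a large mass is mostly consumed in a time independent of $\e$. To our knowledge, the limit $\e\to0$ has not been identified after the blow-up time.

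We find this limit. We allow any damping $f(s)=s^2g(s)$, with $g$ smooth and positive on $[0,\infty)$, such that
\begin{equation}\label{g}
\frac{sg'(s)}{g(s)}\to0,\qquad \G(s):=\int_0^s\frac{g(r)}{1+r}\,dr\to\infty\qquad\text{as }s\to\infty .
\end{equation}
Examples are $g=1$ and $g(s)=\log^p(e+s)$ with $p\ge-1$. The limit is a measure
$$\mu_t=\rho(x,t)\,dx+8\pi\sum_{j=1}^N\delta_{x_j(t)}$$
governed by
\begin{align}
\rho_t&=\Delta\rho-\nabla v\cdot\nabla\rho+\rho^2+\kappa\rho\quad\text{for }x\ne x_j(t),\qquad \nabla v=K*\mu_t,\label{rho}\\
\dot x_j&=(K*\rho)(x_j)+8\pi\sum_{i\ne j}K(x_j-x_i).\label{ode}
\end{align}
We call $\mu_t$ \emph{classical} on an open interval $I$ if the $x_j$ are disjoint $C^1$ curves, \eqref{rho}--\eqref{ode} hold, and $\rho\in C(I;L^1)$ is nonnegative, continuous, bounded on compact time intervals and $C^{2,1}$ off the curves.

Let $\mathsf T$ be the operation that reduces to $8\pi$ every atom of larger mass. A \emph{solution with datum $\mu_0$} is a family $\mu_t$ that is classical on $(0,\infty)$ outside a locally finite set of \emph{singular times}, and whose one-sided narrow limits exist and satisfy
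\begin{equation}\label{rule}
\mu_{t+}=\mathsf T\mu_{t-}\quad\text{for all }t\ge0,\qquad \mu_{0-}:=\mu_0 .
\end{equation}
Narrow convergence means convergence against bounded continuous functions. Let $\mathcal X$ be the set of finite nonnegative measures all of whose atoms have mass at least $8\pi$. It contains every nonnegative $L^1$ function. Our main result is the following.

\begin{theorem}\label{main}
Let $\mu_0\in\mathcal X$ have mass $M$.
\begin{enumerate}
\item[(i)] Problem \eqref{rho}--\eqref{rule} has a unique solution with datum $\mu_0$. It has at most $Me^{\kappa T}/4\pi$ singular times in $(0,T]$. For $t>0$, every atom of $\mu_{t-}$ has mass in $8\pi\mathbb N$.
\item[(ii)] Assume \eqref{g}. Let $0\le u_0^\e\in L^1\cap L^\infty$ converge narrowly to $\mu_0$, with $\e\,\G(\|u_0^\e\|_\infty)\to0$. Then the solution $u_\e$ of \eqref{kse} is global, and as $\e\to0$
$$u_\e(\cdot,t)\to\mu_t\quad\text{narrowly at every nonsingular time }t>0,$$
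with locally uniform convergence to $\rho$ off the curves. Moreover, as measures in space and time,
\begin{equation}\label{loss}
\e f(u_\e)\to 8\pi\sum_j\big(\kappa+\rho(x_j(t),t)\big)\,\delta_{x_j(t)}\,dt+\sum_{t\ge0}(\mu_{t-}-\mu_{t+})\otimes\delta_t .
\end{equation}
\item[(iii)] If $\mu_0^n\in\mathcal X$ and $\mu^n_0\to\mu_0$ narrowly, then $\mu^n_{t+}\to\mu_t$ narrowly at every time $t>0$ that is not singular for $\mu$.
\end{enumerate}
\end{theorem}

Part (ii) applies to any fixed datum $0\le u_0\in L^1\cap L^\infty$, with no condition on symmetry, size or moments. When $\kappa=0$, the limit is the solution of \eqref{ks} until that solution blows up, and it does not depend on $f$ afterwards. By \eqref{loss}, the effect of the damping does not vanish with $\e$. In a collision, two points of mass $8\pi$ become one point of mass $8\pi$.

For the model of \cite{KR} we can follow the mass to the end. We use the following result of Bedrossian and Masmoudi \cite{BM}. For $0<m<8\pi$, \eqref{ks} has exactly one nonnegative mild solution with initial trace $m\delta_0$ and $\sup_t t^{1/4}\|u(t)\|_{4/3}<\infty$. It has the form $t^{-1}\Psi_m(x/\sqrt t)$.

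\begin{theorem}\label{long}
Let $\kappa=0$, $f(u)=u^2$, and let $0\le u_0\in L^\infty$ have mass $M>0$ and finite second moment.
\begin{enumerate}
\item[(i)] If $M>8\pi$, then $\mu_t$ has exactly one atom for all large $t$, and $\mu_t\to8\pi\delta_{x_\infty}$ as $t\to\infty$ for some $x_\infty\in\R^2$.
\item[(ii)] For every $s>0$, $\int u_\e(x,e^{s/\e})\,dx\to\M(s)$ as $\e\to0$, where
$$\int_{\M(s)}^{\min(M,8\pi)}\frac{dm}{\|\Psi_m\|_{L^2}^2}=s .$$
\end{enumerate}
\end{theorem}

Thus the excess over $8\pi$ is consumed in a time of order one, and the rest in a time of order $e^{s/\e}$. In particular, solutions blowing up at $k$ points, as in \cite{BDdPM}, continue with $k$ point masses that eventually merge into one. By scaling, part (ii) also shows that the condition on $\|u_0^\e\|_\infty$ in Theorem~\ref{main} cannot be dropped. We do not treat bounded domains or dampings $u^q$ with $q>2$, and we do not describe the inner profile of the spikes.

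The proof has to overcome three difficulties.
\begin{itemize}
\item The damping might remove too much. For $f=u^2$ the usual estimates give $\|u_\e\|_\infty\le e^{C/\e}$. A peak of that height can lose a fixed amount of mass while it spreads, and so end up below $8\pi$. We prove that $\e\log\|u_\e\|_\infty\to0$. Otherwise the collapse would proceed at the self-similar speed over many scales, and this is impossible for \eqref{ks}.
\item The mass $8\pi$ is exactly the threshold at which a point could dissolve, and at first nothing is known about its path. We prove persistence with a local mass that cannot cross $8\pi$ from above. We then obtain regularity from barriers adapted to a path that is only H\"older continuous.
\item At a singular time $\rho$ may be unbounded and the points may have infinite speed. Uniqueness is then a scale invariant problem, as for vorticity with measure data \cite{GG,BM}. We solve it by duality, using test functions that vanish to second order on the paths.
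\end{itemize}

Section~\ref{sec2} adapts to damped solutions the symmetrization of Senba and Suzuki \cite{SS} and the blow-up analysis of Suzuki \cite{Su} and of Chen, Li and Wang \cite{CLW}. For limits of undamped solutions, \cite{CLW} already shows that atoms have mass $8\pi$ and obey \eqref{ode} when $\rho$ is assumed smooth. Section~\ref{sec3} proves the theorems from four propositions, which are established in Sections~\ref{sec4}--\ref{sec7}. We use freely the interior estimates, Harnack inequality and maximum principles for parabolic equations with bounded drift \cite{Li}.

\section{Limits of weakly damped solutions}\label{sec2}
Let $0\le\chi\le1$ be a smooth radial cut-off, equal to $1$ in $B_1$ and to $0$ outside $B_2$. We recall that
\begin{equation}\label{K}
\big\||K|*u\big\|_\infty\le C\|u\|_1^{1/2}\|u\|_\infty^{1/2},\qquad |K(x)-K(y)|=\frac{|x-y|}{2\pi|x||y|}.
\end{equation}
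In this section we consider nonnegative solutions $u_n$, each of them bounded, of
\begin{equation}\label{gen}
\partial_tu_n=\Delta u_n-\nabla\cdot(u_nK*u_n)+\kappa_nu_n-\gamma_n(x,t)u_n^2\quad\text{in }\R^2\times(a,b].
\end{equation}
We assume $\int u_n\le M$, $0\le\kappa_n\to\kappa$, $\gamma_n\ge0$ and $\|\gamma_n\|_\infty\to0$. Symmetrization gives
\begin{equation}\label{weak}
\frac d{dt}\int\phi u_n=\B(\phi,u_n)+\kappa_n\int\phi u_n-\int\phi\gamma_nu_n^2,
\end{equation}
where
$$\B(\phi,u)=\int u\Delta\phi-\frac1{4\pi}\iint\Theta_\phi\,u(x)u(y),\qquad \Theta_\phi=\frac{(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)}{|x-y|^2}.$$
In particular $|\B(\phi,u_n)|\le C\|\nabla^2\phi\|_\infty$, and $\gamma_nu_n^2$ is bounded in $L^1(dx\,dt)$. By Helly's theorem, along a subsequence, $u_n(t)\to\mu_t$ for every $t$ and $\gamma_nu_n^2\to\sigma$, both against compactly supported functions. We call $(\mu,\sigma)$ a \emph{limit flow} and set $\mu_{a-}=\mu_a$. By \eqref{weak}, the one-sided limits exist, $\mu_{t-}-\mu_{t+}=\sigma(\cdot\times\{t\})$, and for $\phi\in C_c^\infty$
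\begin{equation}\label{weaklim}
\int\phi\,d\mu_{t-}-\int\phi\,d\mu_{s+}=\lim_n\int_s^t\B(\phi,u_n)+\kappa\int_s^t\!\!\int\phi\,d\mu-\int_{\R^2\times(s,t)}\phi\,d\sigma .
\end{equation}
For $\phi\ge0$ the function $\int\phi u_n(t)-C_\phi t$ is nonincreasing. Hence
\begin{equation}\label{sand}
t_n\to t\ \Longrightarrow\ \text{every limit point of $u_n(t_n)$ is $\le\mu_{t-}$, and is $\ge\mu_{t+}$ if $t<b$.}
\end{equation}
Cut-offs of large annuli give
\begin{equation}\label{tight}
\mu_{t-}(\{|x|\ge2R\})+\sigma(\{|x|\ge2R\})\le C\mu_a(\{|x|\ge R\})+CR^{-2}.
\end{equation}
So the limit family is tight, and its total mass changes only through $\kappa$ and $\sigma$. If $u_n(a)$ is tight, the same computation shows that all the convergences are narrow.

By a diagonal argument, a limit of parabolic magnifications of a limit flow is again a limit flow. Next, let $U$ be a bounded solution of \eqref{ks} for $t\le0$, with bounded mass, and let $m=\int U(\cdot,0)$. As $\tau\to\infty$, the functions $\tau U(\sqrt\tau x,\tau t)$ subconverge on $[-3,0]$ to a limit flow with $\sigma=0$ and $\mu_{0-}=m\delta_0$. We call it a \emph{blow-down} of $U$.

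\begin{lemma}\label{virial}
In a limit flow, atoms of $\mu_{t+}$ have mass at most $8\pi$ for $a\le t<b$, and atoms of $\mu_{t-}$ have mass at least $8\pi$ for $a<t\le b$.
\end{lemma}
\begin{proof}
Let $m=\mu_{t_0\pm}(\{0\})>0$ and fix a small $\theta>0$. Let $I_r$ be the open interval between $t_0$ and $t_0\pm\theta r^2$. As $r\to0$ we have $\sigma(\R^2\times I_r)=o(1)$. Applying \eqref{weaklim} to cut-offs at the scale $\theta^{1/4}r$, we find for $t\in I_r$
$$\mu_t(B_{3r}\setminus B_{\theta^{1/4}r})+|\mu_t(B_r)-m|\le C\theta^{1/2}+o(1).$$
Take $\phi=|x|^2\chi(x/r)$. Then $\Delta\phi=4$ and $\Theta_\phi=2$ in $B_r$. Also $|\Theta_\phi|\le C\theta^{1/4}$ when $|x|<\theta^{1/4}r$ and $|y|>3r$. Hence, for large $n$,
$$\B(\phi,u_n(t))=4m-\frac{m^2}{2\pi}+O(\theta^{1/4})+o(1).$$
Since $\int\phi\,d\mu_{t_0\pm}=o(r^2)$ and $\phi\ge0$, \eqref{weaklim} yields
$$0\le\pm\theta r^2\Big(4m-\frac{m^2}{2\pi}+O(\theta^{1/4})\Big)+o(r^2).$$
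Divide by $\theta r^2$, and let $r\to0$ and then $\theta\to0$.
\end{proof}

\begin{lemma}\label{sub}
Given $\eta,M,\bar\kappa$, there are $C,\gamma_0>0$ with the following property. Let $u$ solve \eqref{gen} on $[t_0,t_1]$ with $\kappa\le\bar\kappa$ and $\gamma\le\gamma_0$. Suppose that $u(\cdot,t_0)\le N\le\infty$, that $R\le1$, and that $\int_{B_{2R}(x_0)}u\le8\pi-\eta$ for $t\in[t_0,t_1]$. Then
$$u\le\frac C{R^2}+\frac C{t-t_0+N^{-1}}\quad\text{in }B_R(x_0)\times(t_0,t_1].$$
If $\kappa=0$, the restriction $R\le1$ can be removed.
\end{lemma}
\begin{proof}
Let $d=\min\{2R-|x-x_0|,(t-t_0+N^{-1})^{1/2}\}$. If the statement fails, there are solutions with $\gamma_n\to0$ for which $\max d^2u_n\to\infty$. Rescale at a maximum point $(x_n,t_n)$ by $\lambda_n=u_n(x_n,t_n)^{-1/2}$. The rescaled solutions equal $1$ at the origin and are bounded by $4$ on expanding backward cylinders, cut at the initial time. Their drifts are locally bounded by \eqref{K}, and the mass at distance greater than $L$ contributes $O(1/L)$ to them.

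If $(t_n-t_0)/\lambda_n^2$ stays bounded, then $N\lambda_n^2\to0$. The rescaled initial values then tend to zero, and by the maximum principle so does the value at the origin, which is absurd. So a subsequence converges to a bounded solution $U$ of \eqref{ks} for $t\le0$ with $0<\int U(\cdot,0)<8\pi$. A blow-down of $U$ contradicts Lemma~\ref{virial}. The last assertion follows by scaling.
\end{proof}

For a limit flow, put $\cS=\{(x,t):a<t\le b,\ \mu_{t-}(\{x\})>0\}$. By \eqref{sand} and Lemma~\ref{virial}, $\cS$ is relatively closed and has finite time slices. By \eqref{tight} it is bounded. Near a point outside $\cS$, \eqref{sand} and Lemma~\ref{sub} show that $u_n$ is uniformly bounded. So $\sigma=0$ there, and $u_n$ converges locally uniformly to a strong solution $\rho$ of \eqref{rho}.

\begin{lemma}\label{rigid}
If $\mu_{b-}=m\delta_0$ in a limit flow, then $\rho\equiv0$.
\end{lemma}
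\begin{proof}
For large $R$, the set $\{|x|>R\}\times(a,b]$ does not meet $\cS$, and there $\rho(\cdot,b)=0$. By the strong maximum principle $\rho$ vanishes in this set. The time slices of the complement of $\cS$ are connected, so the same principle gives $\rho\equiv0$.
\end{proof}

\begin{lemma}\label{typeI}
Let $U$ be a bounded solution of \eqref{ks} for $t\le0$, with bounded mass and $U(\cdot,0)\not\equiv0$. Then $\int_{-2\tau}^{-\tau}\int U^2\to\infty$ as $\tau\to\infty$.
\end{lemma}
\begin{proof}
The integral is scale invariant. If it stays bounded along a sequence, some blow-down belongs to $L^2(\R^2\times(-2,-1))$. But a blow-down has constant positive mass and is purely atomic by Lemma~\ref{rigid}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}
We first record three consequences of \eqref{g}:
\begin{equation}\label{gprop}
\begin{gathered}
g(\theta s)/g(s)\to1\ \text{ as $s\to\infty$, locally uniformly in }\theta>0,\\
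\sup_{[0,s]}g=o(\G(s)),\qquad sg(s)\le CSg(S)\ \text{ for }s\le S,\ S\ge1 .
\end{gathered}
\end{equation}
The first two follow by integrating $|g'|=o(g/s)$. The third holds because $sg(s)$ eventually increases to infinity.

We now state the four propositions on which the proof rests.

\begin{proposition}\label{height}
Assume \eqref{g}. For each $\e>0$, nonnegative data in $L^1\cap L^\infty$ give global solutions of \eqref{kse}. If the $u_0^\e$ have bounded mass and $\e\,\G(\|u_0^\e\|_\infty)\to0$, then for every $T<\infty$
$$\e\sup_{t\le T}\G(\|u_\e(t)\|_\infty)\to0 .$$
When $\kappa=0$ one can take $T=\infty$.
\end{proposition}

\begin{proposition}\label{persist}
Let $\mu_t$, $t_2<t\le t_1$, be measures of bounded mass, with one-sided narrow limits at every time. Suppose that in $B_{4R}(x_0)$ they have a locally bounded density that solves \eqref{rho}, and that
$$\mu_t(B_{4R}(x_0))\le8\pi+\tfrac1{10},\qquad \mu_t(B_{4R}(x_0)\setminus B_R(x_0))\le\tfrac1{10}.$$
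Then $\mu_{t_2+}$ has no atom of mass $8\pi$ in $B_R(x_0)$.
\end{proposition}

\begin{proposition}\label{regular}
Suppose that on an open interval a limit flow is continuous in time, and that its atoms form finitely many disjoint continuous curves $x_j(t)$. Then it is classical on that interval, and there
$$\sigma=8\pi\sum_j\big(\kappa+\rho(x_j(t),t)\big)\delta_{x_j(t)}\,dt .$$
\end{proposition}

\begin{proposition}\label{unique}
Let $\mu_t,\mu'_t$ be classical on $(0,h_0)$, with the same narrow limit $\mu_{0+}$ as $t\downarrow0$. If all the atoms of $\mu_{0+}$ have mass $8\pi$, then $\mu_t=\mu'_t$ for small $t>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_0^\e$ be as in (ii). Such data always exist: it is enough to mollify $\mu_0$ at a scale that tends to zero slowly. By Proposition~\ref{height} and \eqref{gprop}, $\gamma_\e=\e g(u_\e)$ tends to zero uniformly on bounded time intervals. So any sequence $\e\to0$ has a subsequence that converges narrowly to a limit flow $(\mu,\sigma)$ on $[0,\infty)$. The mass identity gives
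\begin{equation}\label{mass}
\mu_{t+}(\R^2)+\sigma(\R^2\times[0,t])\le Me^{\kappa t}.
\end{equation}

\emph{Step 1: no mass is lost below $8\pi$.} We claim that if $\int_{B_{2R}(x_0)}u_\e\le8\pi-\eta$ on intervals $I_\e\subset[0,T]$, with $R\le1$ and $\eta>0$ fixed, then
\begin{equation}\label{noloss}
\int_{I_\e}\int_{B_R(x_0)}\e f(u_\e)\to0 .
\end{equation}
Let $N_\e=1+\sup_{t\le T}\|u_\e\|_\infty$, and let $s_\e$ be the left end of $I_\e$. By Lemma~\ref{sub}, in $B_R(x_0)$ we have $u_\e\le S(t):=C_1/(t-s_\e+N_\e^{-1})$, with a constant $C_1\ge T+1$. By \eqref{gprop}, the integral in \eqref{noloss} is at most
$$C\e\int_{I_\e}Sg(S)\,dt\le C\e\,\G(C_1N_\e)\le C\e\,\G(N_\e).$$
This tends to zero by Proposition~\ref{height}.

\emph{Step 2: the rule \eqref{rule}.} Fix $t\ge0$. By \eqref{sand} and \eqref{noloss}, $\mu_{t-}$ and $\mu_{t+}$ differ only at atoms of $\mu_{t-}$. Let $x_0$ be such an atom. Its mass is at least $8\pi$, by Lemma~\ref{virial} or because $\mu_0\in\mathcal X$. The same lemma gives $m:=\mu_{t+}(\{x_0\})\le8\pi$.

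Suppose $m<8\pi$ and put $\eta=(8\pi-m)/10$. Choose $R\le1$ with $\mu_{t-}(\bar B_{4R}(x_0)\setminus\{x_0\})<\eta$. Let
$$\phi=\chi\Big(\frac{x-x_0}{2R}\Big),\qquad \mathcal N(s)=\int\phi u_\e(s).$$
Choose $s_-<t<s_+$ close to $t$, with $s_-=0$ if $t=0$, so that for small $\e$:
\begin{itemize}
\item $\mathcal N(s_-)>8\pi-\eta$ and $\mathcal N(s_+)<m+2\eta$;
\item the first two terms on the right of \eqref{weak} contribute less than $\eta$ on any subinterval of $[s_-,s_+]$;
\item the loss in $(\bar B_{4R}(x_0)\setminus B_R(x_0))\times[s_-,s_+]$ tends to zero.
\end{itemize}
The last property follows from \eqref{sand}, \eqref{noloss} and a finite covering. At some time $s_\e\in(s_-,s_+)$ we have $\mathcal N(s_\e)=8\pi-3\eta$. Then $\mathcal N\le8\pi-2\eta$ on $[s_\e,s_+]$, and by \eqref{noloss} the loss on this interval tends to zero. Hence $\mathcal N(s_+)\ge8\pi-4\eta-o(1)$, a contradiction. This proves \eqref{rule}.

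\emph{Step 3: quantization.} Let $t_0>0$ and $m=\mu_{t_0-}(\{x_0\})$. Magnify parabolically around $(x_0,t_0)$, backward in time. Since $\sigma(\R^2\times(t_0-r^2,t_0))\to0$ as $r\to0$, we obtain a limit flow on $[-1,0]$ that loses no mass in $(-1,0)$ and has left limit $m\delta_0$ at time $0$. For $-1<t<0$ it has mass $m$. It is purely atomic by Lemma~\ref{rigid}, and its atoms have mass $8\pi$ by Lemma~\ref{virial}. So $m\in8\pi\mathbb N$.

\emph{Step 4: atoms persist.} Let $x_0$ be an atom of $\mu_{t_0+}$, $t_0\ge0$. For small $R$, the two mass conditions of Proposition~\ref{persist} hold on some interval $(t_0,t_0+h]$. Suppose that $\mu_{t_1+}$ has no atom in $B_R(x_0)$ at some time $t_1$ in this interval. Since $\cS$ is closed and \eqref{rule} holds, there is a last time $t_2\in[t_0,t_1)$ at which $\mu_{t_2+}$ has one. This contradicts Proposition~\ref{persist}. Hence there is exactly one atom in $B_R(x_0)$ throughout $[t_0,t_0+h]$. It moves continuously because $\cS$ is closed.

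\emph{Step 5: singular times.} Call $t_1>0$ regular if every atom of $\mu_{t_1-}$ has mass $8\pi$ and is the limit of an atom of $\mu_t$ as $t\uparrow t_1$. For $t$ near a regular time, the atoms of $\mu_{t-}$ have mass less than $16\pi$, hence $8\pi$ by Step 3. So $\mu_t$ has no jumps there. By Step 4, Proposition~\ref{regular} applies near $t_1$. In particular the regular times form an open set.

By Steps 3 and 4, every $t_0\ge0$ is followed by an interval of regular times. Starting from $T_0=0$, we can therefore list successive nonregular times $T_1<T_2<\cdots$. As $t\uparrow T_k$, each curve accumulates only at atoms of $\mu_{T_k-}$, so it converges to one of them. An atom of mass $8\pi n$ is reached by $p\le n$ curves, and $(n,p)\ne(1,1)$ for at least one atom. Let $N(t)$ be the number of atoms of $\mu_{t+}$, and put
$$Z(t)=N(t)+\frac1{4\pi}\sigma(\R^2\times[0,t]).$$
Each atom contributes $1-p+2(n-1)$ to the jump of $Z$ at $T_k$. This number is nonnegative, and it is at least $1$ unless $(n,p)=(1,1)$. Between these times $Z$ is nondecreasing, and $Z(T)\le Me^{\kappa T}/4\pi$ by \eqref{mass}. This bounds the number of singular times. So $\mu$ is a solution with datum $\mu_0$, and $\sigma$ is the measure in \eqref{loss}.

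\emph{Step 6: conclusion.} If another solution agrees with $\mu$ before a time $t_0\ge0$, then by \eqref{rule} the two have the same right limit at $t_0$. By Proposition~\ref{unique} they agree a little longer. This proves (i). Since the limit is unique, the whole family converges, which is (ii).

For (iii), fix $t$. Choose nonsingular times $t_n$ of $\mu^n$ slightly larger than $t$, so that $\mu^n_{t_n}-\mu^n_{t+}\to0$. By (ii) we can choose $\e_n\to0$ and data $u_0^n$ with $\e_n\G(\|u_0^n\|_\infty)\to0$, $u_0^n-\mu_0^n\to0$ and $u_{\e_n}(t_n)-\mu^n_{t_n}\to0$. Now (ii) and \eqref{sand} give $u_{\e_n}(t_n)\to\mu_t$.
\end{proof}

\subsection{The mass for large times}
\begin{proof}[Proof of Theorem \ref{long}]
Let $m_\e(t)$ and $I_\e(t)$ be the mass and the second moment of $u_\e$, and let $I_0=I_\e(0)$. Then $m_\e$ is nonincreasing and
\begin{equation}\label{second}
I_\e'\le4m_\e-\frac{m_\e^2}{2\pi}\le8\pi .
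\end{equation}

(i) The mass $m(t)$ of $\mu_t$ equals $M$ until an atom appears, and atoms persist. So $m\ge8\pi$, and \eqref{second} gives
$$\int|x|^2d\mu_t+4\int_0^t(m-8\pi)\le I_0 .$$
Hence $m(t)\downarrow8\pi$. So an atom does appear, eventually there is exactly one, and $\int\rho\to0$. The atoms stay in a bounded set, and $\int|x|\rho\le(I_0\int\rho)^{1/2}\to0$. The first moment of $\mu_{t+}$ equals $\int xu_0-\int_{\R^2\times[0,t]}x\,d\sigma$, which converges as $t\to\infty$. So the position of the atom converges.

(ii) Put $\M_\e(s)=m_\e(e^{s/\e})$. Then
$$\M_\e'(s)=-t\int u_\e^2(x,t)\,dx\qquad\text{at }t=e^{s/\e}.$$
Let $\M$ be a pointwise limit of these monotone functions along a subsequence, and put $M_*=\min(M,8\pi)$. By (i), $\M\le M_*$.

Given $\eta>0$, let $t_\e$ be the first time at which $m_\e\le8\pi-\eta$, if there is one. Let $N_\e=\sup_t\|u_\e\|_\infty$, so that $\e\log N_\e\to0$ by Proposition~\ref{height}. Lemma~\ref{sub} gives $u_\e\le C_\eta/(t-t_\e+N_\e^{-1})$ for $t>t_\e$. Therefore
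$$\M_\e(s)\ge M_*-\eta-C_\eta M\e\log(1+N_\e e^{s/\e}),$$
and so $\M(0+)=M_*$.

By \eqref{second}, $\int u_\e^2\ge cm_\e^3/I_\e\ge cm_\e^3/t$ for $t\ge1$. Hence $\M(s)<8\pi$ for $s>0$. By Lemma~\ref{sub}, for each $s_0>0$ and small $\e$ we have $u_\e\le C/t$ when $t\ge e^{s_0/\e}$. Thus $|\M'_\e|\le C\M_\e$ on $[s_0,\infty)$, and $\M$ is positive and continuous.

Let $s_\e\to s>0$ and $\tau=e^{s_\e/\e}$. The functions $\tau u_\e(\sqrt\tau x,\tau t)$ subconverge in $L^1\cap L^2$, for each $t>0$, to a solution $U$ of \eqref{ks} with
$$U\le C/t,\qquad \int U=\M(s),\qquad \int|x|^2U\le8\pi t .$$
Its initial trace is $\M(s)\delta_0$, so $U(\cdot,1)=\Psi_{\M(s)}$ by \cite{BM}. Hence $\M'=-\|\Psi_{\M}\|_2^2$. Together with $\M(0+)=M_*$, this determines $\M$ and gives the formula.
\end{proof}

\section{The height of the damped solution}\label{sec4}
In this section we prove Proposition~\ref{height}. A local solution of \eqref{kse} continues as long as $N(t)=\|u(t)\|_\infty$ is bounded. It satisfies
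\begin{equation}\label{apriori}
\int u(t)+\e\int_0^t\!\!\int f(u)\le e^{\kappa t}\int u_0,\qquad N'\le N^2+\kappa N-\e f(N),
\end{equation}
the second inequality in the sense of Dini derivatives. The next lemma says that $\G(N)$ cannot keep growing in proportion to the accumulated damping.

\begin{lemma}\label{cascade}
Let $u_n$ solve \eqref{kse} with $\e=\e_n$ on $[0,s_n]$, with uniformly bounded mass. Put $N_n=\|u_n(s_n)\|_\infty$, and suppose that $N_n\to\infty$, $N_ns_n\to\infty$ and $\e_ng(N_n)\to0$. Then there is no $c>0$ such that
\begin{equation}\label{record}
c\int_t^{s_n}\!\!\int f(u_n)\le\G(N_n)-\G(\|u_n(t)\|_\infty)\quad\text{for all $n$ and all }t\in(0,s_n].
\end{equation}
\end{lemma}
\begin{proof}
Assume \eqref{record}. Then $u_n\le N_n$. Let $x_n$ be a maximum point of $u_n(s_n)$, and put
$$U_n(y,\tau)=N_n^{-1}u_n(x_n+N_n^{-1/2}y,\,s_n+N_n^{-1}\tau).$$
By \eqref{gprop}, the rescaled damping $\e_ng(N_nU_n)U_n^2$ is at most $C\e_ng(N_n)$. So a subsequence converges locally uniformly to a bounded solution $U$ of \eqref{ks} for $\tau\le0$, with bounded mass and $U(0,0)=1$.

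Fix $\tau>0$. The second inequality in \eqref{apriori} gives $\|U_n(-\tau)\|_\infty\ge(1-o(1))/(1+\tau)$. Hence \eqref{record} and \eqref{gprop} imply
$$c\int_{-\tau}^0\int U_n^2\,\frac{g(N_nU_n)}{g(N_n)}\le\log(1+\tau)+o(1).$$
By Fatou's lemma, $c\int_{-\tau}^0\int U^2\le\log(1+\tau)$ for all $\tau>0$. Summing over dyadic intervals, we contradict Lemma~\ref{typeI}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
Fix $\e$ and suppose that $u$ blows up at $T^*<\infty$. Let $s_n$ maximize $\G(N(t))-\int_0^t\int f(u)$ over $[0,T^*-1/n]$. By \eqref{apriori} the integral is bounded, so $N_n=N(s_n)\to\infty$ and $s_n\to T^*$. Also \eqref{record} holds with $c=1$.

Since $N\le N_n$ before $s_n$, \eqref{apriori} shows that $\e g(N_n)$ is bounded. The functions $U_n$ above are then locally equicontinuous, so
$$\int_{s_n-1/N_n}^{s_n}\int f(u)\ge c\,g(N_n).$$
The left side tends to zero because the total integral is finite. Hence $g(N_n)\to0$, and Lemma~\ref{cascade} gives a contradiction. So solutions are global.

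Now suppose that, along a sequence $\e\to0$, the quantity $\e\,\G(N(t))$ first reaches some $\eta>0$ at a time $t_\e\le T$. Let $M_T$ bound the right side of the first inequality in \eqref{apriori} for $t\le T$. It is finite also for $T=\infty$ if $\kappa=0$. Put $c=\eta/2M_T$, and let $s_\e$ maximize
$$\G(N(t))-c\int_0^t\!\!\int f(u_\e)$$
over $[0,t_\e]$. Then \eqref{record} holds, and $N_\e=N(s_\e)$ satisfies $\eta/2\le\e\,\G(N_\e)\le\eta$. So $N_\e\to\infty$, and $\e g(N_\e)\to0$ by \eqref{gprop}.

If $N_\e s_\e$ were bounded along a subsequence, \eqref{apriori} would give $N(0)\ge c'N_\e$. Then
$$\e\,\G(N(0))\ge\e\,\G(N_\e)-C\e g(N_\e)\ge\eta/2-o(1),$$
against the hypothesis. So $N_\e s_\e\to\infty$, and Lemma~\ref{cascade} again gives a contradiction.
\end{proof}

\section{Persistence of a critical point mass}\label{sec5}
We use the test function $\zeta(x)=(1-|x|^2)_+^2$, known from local blow-up criteria \cite{BCKZ}. To work exactly at the threshold $8\pi$, we center it at a point where the local mass is largest.

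\begin{proof}[Proof of Proposition \ref{persist}]
Take $x_0=0$, and let $M$ bound the mass. For $0<r<R$ with $Mr^2\le R^2$, put
$$F(t)=\max_{|\xi|\le2R}\int\zeta\Big(\frac{x-\xi}r\Big)\,d\mu_t .$$
This function is locally Lipschitz on $(t_2,t_1]$. Consider a time at which $F$ is differentiable, $\mu_t$ is continuous and $F>8\pi-\frac1{10}$. The ball $B_r(\xi)$ around a maximum point must meet $B_R$, so $\xi$ is an interior maximum. Translate and rescale so that $\xi=0$ and $r=1$, and write
$$m=\int_{B_1}\rho,\qquad I=\int_{B_1}|x|^2\rho,\qquad b=\int_{B_1}x\rho .$$
Since $1-\zeta\ge|x|^2$ in $B_1$, we have $m\ge F+I$, and so $I\le\frac15$. Criticality of $\xi$ means $\int\rho\nabla\zeta=0$. This reads $b=\int_{B_1}x|x|^2\rho$, so $|b|\le I$.

For $x,y\in B_1$ we have $\Delta\zeta=-8+16|x|^2$ and
$$\Theta_\zeta=-4+2(|x|^2+|y|^2)+2\frac{(|x|^2-|y|^2)^2}{|x-y|^2}\le-4+4(|x|^2+|y|^2)+4x\cdot y .$$
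Hence diffusion and the attraction within $B_1$ contribute to the derivative of $\int\zeta\rho$ at least
$$-8m+16I+\frac{m^2-2mI-|b|^2}\pi\ \ge\ \frac{m-2I}\pi(F-8\pi)+\frac{m-3I}\pi I .$$
In the attraction by the mass outside $B_1$ we may subtract $K(-y)$, since $\int\rho\nabla\zeta=0$. For $|x|<1\le|y|$, \eqref{K} and $|x-y|\ge|y|(1-|x|)$ give
$$|\nabla\zeta(x)|\,|K(x-y)-K(-y)|\le\frac{4|x|^2}{\pi|y|^2}.$$
Moreover $\int_{|y|\ge1}|y|^{-2}d\mu\le\frac15+Mr^2/4R^2\le1$. So this contribution is at least $-4I/\pi$. The growth term is nonnegative, and $m-3I-4>0$. In the original variables we have proved
$$r^2F'\ge\frac{m-2I}\pi\,(F-8\pi),\qquad 0\le\frac{m-2I}\pi\le9 .$$

If $\mu_{t_2+}$ had an atom of mass $8\pi$ in $B_R$, then $\liminf_{t\downarrow t_2}F\ge8\pi$. Gronwall's inequality would give $F(t_1)\ge8\pi$ for all small $r$. This is impossible, because $\rho(\cdot,t_1)$ is locally bounded.
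\end{proof}

\section{The regular part near a point mass}\label{sec6}
In the frame of a point mass, \eqref{rho} is governed by
$$\cL=\partial_t-\Delta-\Big(\frac{4y}{|y|^2}+B(y,t)\Big)\cdot\nabla .$$
For $B=0$ and radial functions this is the six dimensional heat operator that appears in \cite{BDdPM}. If $B$ is bounded, then $\cL|y|^{-1}\ge0$ for small $|y|$. Adding small multiples of $|y|^{-1}$, we see that the comparison principle holds near $y=0$ for functions that are $o(|y|^{-1})$, with no condition at $y=0$.

\begin{lemma}\label{holder}
Let $|w|$, $|B|$ and $|\cL w|$ be bounded by $C_0$ in $(B_1\setminus\{0\})\times(-1,0]$. Then $w$ extends to a H\"older continuous function in $B_{1/2}\times(-\frac12,0]$, with exponent and norm depending only on $C_0$.
\end{lemma}
\begin{proof}
Let $Q_r=(B_r\setminus\{0\})\times(-r^2,0]$ with $r$ small, and let $\omega$ be the oscillation of $w$ in $Q_{2r}$. After adding a constant and possibly changing sign, we may assume $0\le w\le\omega$ in $Q_{2r}$ and $w(re_1,-2r^2)\ge\omega/2$. In the annulus $r/2<|y|<2r$ the drift is $O(1/r)$. So Harnack's inequality gives $w\ge c\omega-Cr^2$ on $\{|y|=r\}\times[-r^2,0]$. Since $\cL(|y|^2+2t)=-10+O(r)<0$, comparison in $Q_r$ yields
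$$w\ge\frac{c\omega}{2r^2}(|y|^2+2t+r^2)-Cr^2 .$$
Hence the oscillation in $Q_{r/2}$ is at most $(1-c/4)\omega+Cr^2$. The same holds at other times. Iteration and interior estimates finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
Fix a time $t_1$, one of the curves $x(t)$, and a small $\eta>0$. By Lemma~\ref{virial} the atoms have mass $8\pi$. By continuity we can choose $R$, and then $h\le\eta^2R^2$ with $\kappa h\le\eta$, so that for $|t-t_1|\le h$:
\begin{itemize}
\item $x(t)\in B_R(x(t_1))$, and it is the only atom in $B_{4R}(x(t_1))$;
\item $\int_{B_{4R}(x(t_1))}\rho\le\eta$ and $\sigma(\R^2\times[t_1-h,t_1+h])\le\eta$.
\end{itemize}
We write $t_0=t_1-h$ and $y=x-x(t)$.

\emph{Step 1: a H\"older bound for the curve.} For $s<t$ put $r=\sqrt{t-s}$ and
\begin{equation}\label{test}
\phi(x)=(x-x(s))_i\,\chi\big((x-x(s))/r\big),\qquad i=1,2 .
\end{equation}
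Suppose that the curve stays in $\bar B_{r/2}(x(s))$ up to a time $s'\le t$. The function $\phi$ is affine in $B_r(x(s))$, so the atom contributes neither to the term with $\Delta\phi$ nor to the self-interaction. Thus $\lim|\B(\phi,u_n)|\le C\eta/r+C/R$ on $[s,s']$, and \eqref{weaklim} gives $|x(s')-x(s)|\le C\eta r$. By continuity the curve never reaches $\partial B_{r/2}(x(s))$. Hence
\begin{equation}\label{half}
|x(t)-x(s)|\le C\eta\sqrt{|t-s|}.
\end{equation}

\emph{Step 2: a subcritical bound for $\rho$.} Let $0<|y|^2\le t-t_0$. By \eqref{half}, the backward cylinder of radius $|y|/2$ at $(x,t)$ avoids the curve. Lemma~\ref{sub} and interior estimates give $\rho\le C|y|^{-2}$ and $|\nabla\rho|\le C|y|^{-3}$ in a smaller cylinder. Since the local mass is at most $\eta$, it follows that $\rho\le C\eta^{1/3}|y|^{-2}$. Consequently, in $\Omega=\{0<|y|^2<(t-t_0)/4\}$,
\begin{equation}\label{small}
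\rho+\kappa\le\frac{C\eta^{1/3}}{|y|^2},\qquad \Big|\nabla v+\frac{4y}{|y|^2}\Big|\le\frac{C\eta^{1/3}}{|y|}.
\end{equation}

We need substitutes for $|y|^{-q}$ that are differentiable in time. Extend $x(t)$ by constants, and let $x^k$ be its mollification at the time scale $4^{-k}$. By \eqref{half}, $|x^k(t)-x(t)|\le C\eta2^{-k}$ and $|\dot x^k|\le C\eta2^k$. Take $\varphi\in C_c^\infty(\{\frac12<|z|<2\})$ with $\sum_{k\in\mathbb Z}\varphi(2^kz)=1$ for $z\neq0$, and set
$$b_q(x,t)=\sum_k\varphi\big(2^k(x-x^k(t))\big)\,|x-x^k(t)|^{-q}.$$
Then $|\nabla^l(b_q-|y|^{-q})|\le C\eta|y|^{-q-l}$ for $l\le2$, and $|\partial_tb_q|\le C\eta|y|^{-q-2}$.

The operator $\mathcal P=\partial_t-\Delta+\nabla v\cdot\nabla-\rho-\kappa$ annihilates $\rho$. By \eqref{small},
$$\mathcal Pb_q\ge\big(q(4-q)-C\eta^{1/3}\big)|y|^{-q-2}\quad\text{in }\Omega .$$
Since $\frac3{4(t-t_0)}\le\frac3{16}|y|^{-2}$ in $\Omega$, the function $(t-t_0)^{-3/4}b_{1/2}+\delta b_3$ is a supersolution for every $\delta>0$ when $\eta$ is small. By \eqref{small} it exceeds $\rho$ on $|y|^2=(t-t_0)/4$, and also wherever $|y|$ is small enough. We apply the comparison principle and let $\delta\to0$. Near $(x(t_1),t_1)$ this gives
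\begin{equation}\label{sqrt}
\rho\le C|y|^{-1/2}.
\end{equation}

\emph{Step 3: the equation of motion.} Let $A(t)$ be the right side of \eqref{ode}. It is continuous by \eqref{sqrt}. For $\phi$ as in \eqref{test} we can now undo the symmetrization:
$$\lim_n\B(\phi,u_n)=8\pi A_i+\int\rho\,(\Delta\phi+\nabla v\cdot\nabla\phi)=8\pi A_i+O(r^{1/2}).$$
Also $\int|\phi|\rho=O(r^{5/2})$, and near the curve $\sigma$ is carried by the curve. So \eqref{weaklim} gives
$$\Big|x(t)-x(s)-\int_s^tA\Big|\le C(t-s)^{5/4}+C\,\sigma(\R^2\times[s,t])\max_{s\le s'\le t}|x(s')-x(s)| .$$
Since $\sigma\le\eta$, the curve is Lipschitz. Letting $t-s\to0$, we obtain $\dot x=A$.

\emph{Step 4: continuity of $\rho$.} In the moving frame, $\cL\rho=\rho^2+\kappa\rho\le C/|y|$ with $B$ bounded. For small $|y|$ and $t>s$,
$$\cL(-|y|)\ge\frac4{|y|},\qquad \cL(|y|^2+t-s)^{-1/4}\ge\Big(\frac32-C|y|\Big)(|y|^2+t-s)^{-5/4}\ge0 .$$
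Fix $s$ slightly less than $t_1$. By \eqref{sqrt} and comparison,
$$\rho\le C(|y|^2+t-s)^{-1/4}+C(1-|y|)$$
near the curve. So $\rho$ is bounded near $(x(t_1),t_1)$, and it is continuous by Lemma~\ref{holder}. Off the curves the drift is continuous in $t$ and smooth in $x$, so $\rho$ is $C^{2,1}$. Tightness and Lemma~\ref{sub} give boundedness at infinity and continuity in $L^1$.

\emph{Step 5: the loss.} Test \eqref{gen} with $\chi_r=\chi((x-x(t))/r)$ and let $n\to\infty$. In the sense of distributions in $t$,
$$\frac d{dt}\int\chi_r\,d\mu_t=\int\rho\big(\Delta\chi_r+(\nabla v-\dot x)\cdot\nabla\chi_r\big)+\kappa\int\chi_r\,d\mu_t-\int\chi_r\,d\sigma .$$
Now let $r\to0$. We have $\int\chi_r\,d\mu_t\to8\pi$, $\int\Delta\chi_r=0$ and $\int K(y)\cdot\nabla\chi_r=1$. Since $\rho$ is continuous, $\sigma=8\pi(\rho(x(t),t)+\kappa)\delta_{x(t)}dt$ near the curve.
\end{proof}

\section{Uniqueness from a singular time}\label{sec7}
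In this section we prove Proposition~\ref{unique}. Write $\mu_{0+}=\rho_0+8\pi\sum_{j=1}^N\delta_{p_j}$, where the measure $\rho_0$ has no atoms.

\subsection{Preliminary estimates}
As $t\downarrow0$, each curve of $\mu$ converges to some $p_j$. Two curves cannot have the same limit, since $p_j$ has mass $8\pi$. By Proposition~\ref{persist}, every $p_j$ is the limit of a curve. So we may label the curves so that $x_j(0+)=p_j$, and then $\rho(t)\to\rho_0$ narrowly. The same holds for $\mu'$.

Cutting off near the curves, as in Step 5 above, we get for bounded test functions with bounded derivatives
\begin{equation}\label{wrho}
\frac d{dt}\int\phi\rho=\int\rho\,(\phi_t+\Delta\phi+\nabla v\cdot\nabla\phi+\kappa\phi)-8\pi\sum_j\rho(x_j)\phi(x_j).
\end{equation}
Taking $\phi=1$ shows that $\rho(x_j(t),t)$ is integrable near $t=0$. With \eqref{ode}, \eqref{wrho} becomes
\begin{equation}\label{wmu}
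\frac d{dt}\int\phi\,d\mu=\int\phi_t\,d\mu+\int\rho\,(\Delta\phi+\kappa\phi)-\frac1{4\pi}\iint_{x\ne y}\Theta_\phi\,d\mu\,d\mu-8\pi\sum_j\rho(x_j)\phi(x_j).
\end{equation}

\begin{lemma}\label{crit}
$t\|\rho(t)\|_\infty\to0$ as $t\downarrow0$.
\end{lemma}
\begin{proof}
Suppose that $t_n\|\rho(t_n)\|_\infty\ge c$ with $t_n\to0$. By almost maximizing $(t-t_n/2)\|\rho(t)\|_\infty$ over $[t_n/2,t_n]$, we find times $s_n\to0$ such that $N_n=\|\rho(s_n)\|_\infty\to\infty$ and $\rho\le4N_n$ on $[s_n-c'/N_n,s_n]$. Rescale lengths by $N_n^{-1/2}$. By \eqref{K} and \eqref{ode}, the rescaled field $K*\rho$ and the rescaled velocities are bounded, and the curves are far apart. By Lemma~\ref{holder} and interior estimates, the rescaled densities are equicontinuous at the final time. So $\rho(s_n)$ has a fixed amount of mass in some ball of radius $N_n^{-1/2}$. This is impossible, since $\rho(s_n)$ converges narrowly to a measure without atoms.
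\end{proof}

Given $\eta>0$, Lemma~\ref{crit} and \eqref{K} provide $h\le\eta^2$ such that, for both solutions and $0<t\le h$,
\begin{equation}\label{eta}
\|\rho(t)\|_\infty\le\frac{\eta^2}t,\qquad \big\||K|*\rho\big\|_\infty+|\dot x_j|\le\frac{C\eta}{\sqrt t}.
\end{equation}
We take $h$ so small that the $p_j$ are at mutual distances at least $\sqrt h/\eta$. Below, $C$ does not depend on $\eta$ or $h$.

\subsection{The adjoint problem}
Fix $t_1\le h$ and set
$$b=8\pi\sum_jK(x-x_j(t)),\qquad d=\min_j|x-x_j(t)|,$$
$$\theta=\min(t,t_1-t),\qquad \omega=(t_1-t)^{-1/2}(t_1/t)^{1/4}.$$

\begin{lemma}\label{adjoint}
Let $\phi_1\in C_c^\infty(\R^2\setminus\{x_j(t_1)\}_j)$ with $|\phi_1|\le1$. There is a solution of $\phi_t+\Delta\phi+b\cdot\nabla\phi=0$ off the curves, for $0<t<t_1$, with $\phi(t_1)=\phi_1$, $|\phi|\le1$ and
\begin{equation}\label{adj}
\frac{|\phi|}d+|\nabla\phi|\le C\omega\min\Big(1,\frac d{\sqrt\theta}\Big).
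\end{equation}
\end{lemma}
\begin{proof}
We solve the problem in $\{d>\delta,\ |x|<1/\delta\}$ with zero lateral data and let $\delta\to0$. The maximum principle gives $|\phi|\le1$, and the following barriers are independent of $\delta$. In the variable $y=x-x_j(t)$, for $|y|\le\sqrt{t_1}$, the operator is
$$\cL^*=\partial_t+\Delta+\Big(-\frac{4y}{|y|^2}+B\Big)\cdot\nabla,\qquad |B|\le\frac{C\eta}{\sqrt t}.$$

Fix $t$ and put $\theta=\theta(t)$. In the region $D=\{(y,s):s\ge t,\ |y|^2<t+\theta-s\}$,
$$\cL^*\frac{|y|^2}{t+\theta-s}\le\frac{-3+2|B||y|}{t+\theta-s}\le0 .$$
Hence
\begin{equation}\label{quad}
|\phi(x,t)|\le\frac{|y|^2}\theta\sup_D|\phi|\qquad\text{for }|y|^2\le\theta .
\end{equation}
With $|\phi|\le1$, this proves the bound on $|\phi|$ in \eqref{adj} for $t\ge t_1/2$. For $t\le t_1/2$ we use
$$\cL^*\big(t^{-1/4}|y|\big)\le t^{-1/4}\Big(-\frac{|y|}{4t}-\frac3{|y|}+\frac{C\eta}{\sqrt t}\Big)\le0 .$$
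Comparison in $\{|y|\le\sqrt{t_1}\}\times(0,t_1/2]$ gives $|\phi|\le C\omega d$. Inserting this in \eqref{quad} completes the bound on $|\phi|$.

For the gradient, apply the interior estimate in $B_\ell(x)\times[t,t+\ell^2]$, with $\ell=\frac14\min(d,\sqrt{t_1-t})$. By \eqref{eta} the curves move by at most $C\eta\ell$ in this time, so $|b|\le C/\ell$ there. Thus $|\nabla\phi(x,t)|\le C\ell^{-1}\sup|\phi|$, with the supremum over that cylinder. We use the bound just proved if $d\le\sqrt{t_1-t}$, and $|\phi|\le1$ otherwise.
\end{proof}

\subsection{Proof of Proposition \ref{unique}}
Put $w=\rho'-\rho$ and $z_j=x_j'-x_j$, and let
$$X=\sup_{0<t\le h}\|w(t)\|_1,\qquad Y=\sup_{0<t\le h}t^{-1/2}\sum_j|z_j(t)| .$$
Both are finite, and $|z_j|\le C\eta\sqrt t$ by \eqref{eta}.

\emph{The densities.} We use the function $\phi$ of Lemma~\ref{adjoint} in \eqref{wrho} for both solutions. This is justified by cutting off near the curves $x_j$, where $\phi=O(d^2)$ and $\nabla\phi=O(d)$. With $b'$ defined from the curves $x_j'$, we get
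\begin{equation}\label{diff}
\frac d{dt}\int\phi w=\int\nabla\phi\cdot\big(w\,K*\rho'+\rho\,K*w+\rho'(b'-b)\big)+\kappa\int\phi w-8\pi\sum_j\rho'(x_j')\phi(x_j').
\end{equation}
By \eqref{eta} and \eqref{adj}, the terms containing $w$ are at most $C\eta\,\omega t^{-1/2}X+\kappa X$. The last term is at most $C\eta\,\omega t^{-1/2}Y$. For the remaining one, \eqref{K} and the inequality $\min(1,d/\sqrt\theta)\le d^{1/2}\theta^{-1/4}$ give
$$\int\rho'|\nabla\phi||b'-b|\le\frac{C\omega}{\theta^{1/4}}\sum_j|z_j|\int\frac{\rho'\,dx}{|x-x_j|^{1/2}|x-x_j'|}\le\frac{C\eta\,\omega}{\theta^{1/4}t^{1/4}}\,Y .$$
Here we used $\int\rho'|x-p|^{-3/2}dx\le C\|\rho'\|_\infty^{3/4}\|\rho'\|_1^{1/4}$ for every $p$. Note that $t^{-1/2}\le\theta^{-1/4}t^{-1/4}$, and that $\int_0^{t_1}\omega\,\theta^{-1/4}t^{-1/4}dt$ is a finite constant independent of $t_1$.

We claim that $\int\phi(t)w(t)\to0$ as $t\to0$. Let $\psi$ be the mollification of $\phi(\cdot,t)$ at the scale $\sqrt t$, and write $\omega=\omega(t)$. Then
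$$|\psi-\phi(\cdot,t)|\le C\omega\sqrt t,\qquad |\nabla^2\psi|\le C\omega/\sqrt t .$$
Moreover $|\psi|\le C\omega\sqrt t$ at all the points $x_j(s)$ and $x_j'(s)$ with $s\le t$. By \eqref{wmu}, both $\int\psi\,d\mu_t$ and $\int\psi\,d\mu_t'$ differ from $\int\psi\,d\mu_{0+}$ by $O(\omega\sqrt t+t)$. Since $\omega\sqrt t=O((t/t_1)^{1/4})$, the claim follows.

Integrating \eqref{diff} and taking the supremum over $\phi_1$ and $t_1$, we obtain
\begin{equation}\label{X}
X\le C\eta(X+Y).
\end{equation}

\emph{The positions.} Let $r=\sqrt{t_1}$. We use in \eqref{wmu}, for both solutions and $0<t\le t_1$,
$$\phi(x,t)=(x-x_j(t))_i\,\chi\big((x-x_j(t))/r\big).$$
This function is affine in a ball that contains both $x_j$ and $x_j'$, and it vanishes near the other atoms. Hence
$$\int\phi\,d(\mu'-\mu)=8\pi(z_j)_i+\int\phi w,\qquad \int\phi_t\,d(\mu'-\mu)=-\dot x_j\cdot\int w\nabla\phi .$$
The first expression tends to zero as $t\to0$. The second is at most $C\eta t^{-1/2}X$. The other terms containing $w$ are at most $CX/r$. The loss term is at most $C\eta t^{-1/2}Y$.

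It remains to account for the displacement of the atoms in the double integral. For $x$ between $x_j$ and $x_j'$, we have $\Theta_\phi(x,y)=0$ if $|y-x_j|<r$, and $|\nabla_x\Theta_\phi|\le C|y-x_j|^{-2}$ otherwise. Near the other atoms, $|\nabla_x\Theta_\phi|$ is bounded independently of $\eta$ and $h$. By \eqref{eta}, the displacement therefore changes the double integral by at most
$$C\Big(\frac\eta{r\sqrt t}+1\Big)\sqrt t\,Y\le\frac{C\eta}r\,Y .$$
Integrating over $(0,t_1)$, we find $|z_j(t_1)|\le CrX+C\eta rY$. That is,
$$Y\le CX+C\eta Y .$$
For small $\eta$, this inequality and \eqref{X} give $X=Y=0$. \qed

\end{document}
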